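\documentclass[reqno,12pt]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,urlcolor=blue,citecolor=blue]{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CT}{\mathcal T}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\bK}{\bar K}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\begin{document}

\title[Unramified cohomology and $R$-equivalence]{Unramified cohomology and $R$-equivalence: universal torsors over generalized Ch\^atelet surfaces}
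\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over any finitely generated field of characteristic zero, we construct a geometrically rational surface with a universal torsor which has a rational point and becomes rational over two extensions of coprime degrees, but is not retract rational. A smooth compactification of this torsor is universally $CH_0$-trivial, so its unramified cohomology is constant in every degree and over every extension of the ground field. Nevertheless it can have arbitrarily many $R$-equivalence classes, and the same holds for any prescribed number of its first symmetric powers. Thus cohomological invariants do not suffice to decide the rationality of universal torsors over surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic $0$ and $Y$ a smooth, projective, geometrically integral $k$-variety. One says that $Y$ is \emph{universally $CH_0$-trivial} if the degree map $CH_0(Y_F)\to\BZ$ is bijective for every field $F\supset k$. By a theorem of Merkurjev \cite[Theorem 2.11]{Me}, this holds exactly when $Y$ has no nonconstant unramified element in any cycle module. In particular it gives
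$$H^i_{nr}(Y_F,\BQ/\BZ(j))=H^i(F,\BQ/\BZ(j))$$
for all $i$, $j$ and $F$. Manin's \emph{$R$-equivalence} on $Y(k)$ is the equivalence relation generated by the pairs $(f(0),f(\infty))$, for $f:\BP^1_k\to Y$ a morphism. If $Y$ is retract rational, for instance stably rational, then $Y$ is universally $CH_0$-trivial and $Y(F)/R$ is a single point for every $F\supset k$ (see \cite[\S 3]{CT19}).

Let $X$ be a smooth, projective, geometrically rational $k$-surface, $\CT\to X$ a universal torsor with a $k$-point, and $\CT^c$ a smooth compactification of $\CT$. Colliot-Th\'el\`ene and Sansuc asked whether $\CT$ is $k$-rational, or at least stably so \cite[\S 2.8]{CTS87}. It is rational for Ch\^atelet surfaces \cite{CTSSD} and for del Pezzo surfaces of degree $4$ (Tschinkel and Zhang \cite{TZ}). Cao tested the question with unramified cohomology. He proved that $H^3_{nr}(\CT^c,\BQ/\BZ(2))$ is finite modulo constants \cite[Th\'eor\`eme 1.2]{Cao1}, and constant for the \emph{generalized Ch\^atelet surfaces} $y^2-az^2=P(x)$ \cite[Th\'eor\`eme 5.1]{Cao2}. Scavia, Tschinkel and Zhang \cite{STZ} recently gave a negative answer. Over number fields, their torsors carry nonconstant unramified classes of degree $3$. Over function fields, they also use zero-cycles on $\CT^c$ and $R$-equivalence on $X$.

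These results leave open whether unramified cohomology, taken in all degrees and over all extensions of $k$, detects every universal torsor which is not stably rational. We show that it does not (Theorem \ref{main} and Example \ref{overQ}):

\begin{thm}\label{intro1}
Let $m$ be a product of $r\geq1$ distinct odd primes congruent to $2$ modulo $3$. Let $X$ be the generalized Ch\^atelet surface over $\BQ$ defined by
$$y^2+3z^2=\bigl((x^3-m)^2-m^3\bigr)\bigl((x^3-m)^2+3m^3\bigr),$$
and let $\CT\to X$ be the universal torsor trivial at a rational point above $x=\infty$.

(1) The variety $\CT$ is rational over $\BQ(\sqrt{-3})$ and over a number field of odd degree. In particular, $\CT^c$ is universally $CH_0$-trivial.

(2) The set $\CT^c(\BQ)/R$ has at least $2^{r-1}$ elements, and $\CT^c(\BQ_p)/R$ has at least two elements for each prime $p$ dividing $m$. In particular, $\CT$ is not retract rational.
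\end{thm}

The phenomenon occurs over every finitely generated field, and it persists on symmetric powers (Corollary \ref{fg}):

\begin{thm}\label{intro2}
Let $k$ be a finitely generated extension of $\BQ$, and let $N\geq 2$. There is a generalized Ch\^atelet surface over $k$ with a universal torsor $\CT$ having a $k$-point, such that:

(1) $\CT$ is rational over a quadratic extension of $k$ and over an extension of odd degree;

(2) for $1\leq n\leq N$, every smooth projective model $Y$ of $\Sym^n\CT$ satisfies $\#\,Y(k)/R\geq N$.
\end{thm}

We do not decide the question of Colliot-Th\'el\`ene and Sansuc for cubic surfaces, nor for surfaces with stably permutation Picard module.

Our surfaces are pull-backs of Ch\^atelet surfaces by $x\mapsto x^\ell$, with $\ell$ an odd prime. Over an extension of odd degree, all but four of their singular fibres split. The use of a polynomial of odd degree whose splitting field contains $\sqrt a$ goes back to \cite{BCTSSD}. We place the singular fibres $p$-adically close to a closed point of degree $\ell$ of the line. The fibre of $\CT$ at the base point is a torus carrying an unramified quaternion class, of the kind familiar from biquadratic norm tori (cf.\ \cite{CTS77}). This class extends to $\CT$ only with ramification. The main point is that the ramification stays too far from the rational points to affect $R$-equivalence. To prove it, we follow a rational curve through the Gauss valuations between two of its rational points. This device is used for a different invariant in \cite[\S 3]{STZ}; it is related to the specialization of $R$-equivalence \cite{Ko}.

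\medskip

For a field or an \'etale algebra $E$ over $k$, we write $E[\sqrt a]=E[T]/(T^2-a)$. We denote by $R_{E/k}$ the Weil restriction, and by $(a,c)$ the class of a quaternion algebra in the Brauer group. The set $Y(k)/R$ is a birational invariant of smooth projective $k$-varieties \cite[Proposition 10]{CTS77}.

\section{Universal torsors over generalized Ch\^atelet surfaces}\label{sec2}

Let $a\in k^\times$ and let $P\in k[x]$ be monic and separable, of even degree, with $P(0)\neq0$. Put $E=k[x]/(P)$ and let $\xi\in E$ be the class of $x$. Assume that $a$ is not a square in any of the fields whose product is $E$. The equation $y^2-az^2=P(x)$ then defines a smooth, projective, relatively minimal conic bundle $X\to\BP^1_k$. Its fibre at infinity is smooth and has a $k$-point $O$. Let $\CT\to X$ be the universal torsor trivial at $O$, and let
$$W\subset\BA^2_k\times R_{E[\sqrt a]/k}\BG_m$$
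be the smooth variety defined by
\begin{equation}\label{eqW}
u_0-\xi u_1=N_{E[\sqrt a]/E}(Z).
\end{equation}
We recall two known results.

\begin{prop}[{\cite[\S 2.6]{CTS87}; see \cite[Lemma 2.1]{STZ} for this form}]\label{model}
The variety $\CT$ is $k$-birational to $W\times\BA^2_k$.
\end{prop}

\begin{thm}[{\cite{CTSSD}; see \cite[\S 2.8]{CTS87}}]\label{chatelet}
If $\deg P=4$, then $\CT$ is $k$-rational.
\end{thm}

From now on, $\ell$ is an odd prime and
$$a=(-1)^{(\ell-1)/2}\,\ell .$$
Thus every field of characteristic $0$ containing a primitive $\ell$-th root of unity contains $\sqrt a$.

\begin{defi}
A prime $p\neq 2,\ell$ is \emph{admissible} for $(k,\ell)$ if $a$ is not a square modulo $p$ and $k$ can be embedded in $\BQ_p$.
\end{defi}

\begin{lem}\label{primes}
If $k$ is finitely generated over $\BQ$ and $a$ is not a square in $k$, there are infinitely many admissible primes.
\end{lem}

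\begin{proof}
Write $k=k_0(B)$, with $k_0$ a number field and $B$ a smooth, geometrically integral $k_0$-variety. By Chebotarev's theorem, there are infinitely many primes $p$ for which $k_0$ embeds in $\BQ_p$ and $a$ is not a square modulo $p$. For almost all of them $B(\BQ_p)\neq\emptyset$, by the Lang--Weil estimates and Hensel's lemma. By Baire's theorem, some point of $B(\BQ_p)$ avoids the countably many proper closed subvarieties of $B$ defined over $k_0$. Such a point is an embedding $k\hookrightarrow\BQ_p$.
\end{proof}

Let $m$ be a product of $r\geq1$ distinct admissible primes, and fix an embedding $k\hookrightarrow\BQ_p$ for each $p\mid m$. Put
$$b_1=m,\qquad b_2=am,\qquad k_j=k(\sqrt{b_j}),\qquad L=k(\sqrt a,\sqrt m),\qquad \theta_j=m\bigl(1+\sqrt{b_j}\bigr)\in k_j,$$
and
\begin{equation}\label{eqP}
P(x)=\prod_{j=1}^2N_{k_j/k}(x^\ell-\theta_j)=\prod_{j=1}^2\bigl((x^\ell-m)^2-m^2b_j\bigr).
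\end{equation}

For $p\mid m$, the extension $\BQ_p(\sqrt a,\sqrt m)/\BQ_p$ has degree $4$. So $L/k$ is biquadratic and $L=k_1(\sqrt a)=k_2(\sqrt a)$. The roots of $x^\ell-\theta_j$ have $p$-adic valuation $1/\ell$, while the value group of $\BQ_p(\sqrt{b_j})$ is $\frac12\BZ$. Hence $x^\ell-\theta_j$ is irreducible over $\BQ_p(\sqrt{b_j})$, and a fortiori over $k_j$. It follows that
$$E=E_1\times E_2,\qquad \xi=(\xi_1,\xi_2),\qquad E_j=k_j(\xi_j),\qquad \xi_j^\ell=\theta_j,$$
where $E_j$ is a field of degree $\ell$ over $k_j$. As $\ell$ is odd, $\sqrt a\notin E_j$. The assumptions made at the beginning of this section are therefore satisfied. In the rest of the paper, $X$, $\CT$ and $W$ are attached to the polynomial \eqref{eqP}.

\begin{prop}\label{coprime}
The variety $\CT$ is rational over $k(\sqrt a)$ and over an extension of $k$ of odd degree.
\end{prop}

\begin{proof}
Over a factor $E'$ of $E$ in which $a$ has become a square, equation \eqref{eqW} reads $u_0-\xi u_1=Z'Z''$ with $Z',Z''\in E'^{\times}$. One can solve for $Z''$, and this factor contributes a rational torus to the birational type of $W$. Over $k(\sqrt a)$ all the factors are of this kind, so $W$ and $\CT$ are rational over that field.

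Multiplication by $\ell$ on the torus $R_{k_1/k}\BG_m\times R_{k_2/k}\BG_m$ is finite \'etale of degree $\ell^4$. Its fibre at $(\theta_1,\theta_2)$ thus has a closed point of odd degree, with residue field $k'$ say. The algebra $k'_j=k_j\otimes_kk'$ is a field which does not contain $\sqrt a$, and $\theta_j=\eta_j^\ell$ for some $\eta_j\in k_j'$. We get
$$E_j\otimes_kk'\simeq k_j'\times E_j',$$
where $\xi_j$ maps to $\eta_j$ in the first factor, and each field occurring in $E_j'$ contains a primitive $\ell$-th root of unity, hence $\sqrt a$.

Consequently $W_{k'}$ is birational to $W_1\times\BA^{4\ell-4}_{k'}$, where $W_1$ is the variety \eqref{eqW} attached to
$$P_1(x)=N_{k'_1/k'}(x-\eta_1)\,N_{k'_2/k'}(x-\eta_2).$$
Since $\eta_j$ generates $k'_j$ over $k'$ and $k_1'\not\simeq k_2'$, this quartic is separable, $P_1(0)\ne0$, and $k'[x]/(P_1)\simeq k_1'\times k_2'$. By Proposition \ref{model} and Theorem \ref{chatelet}, $W_1\times\BA^2_{k'}$ is rational. Hence $\CT_{k'}$ is rational.
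\end{proof}

\begin{cor}\label{trivial}
The variety $\CT^c$ is universally $CH_0$-trivial. For every field $F\supset k$ and all $i,j$, one has $H^i_{nr}(\CT^c_F,\BQ/\BZ(j))=H^i(F,\BQ/\BZ(j))$.
\end{cor}

\begin{proof}
The degree map on $CH_0(\CT^c_F)$ is onto because $\CT(k)\neq\emptyset$. If $\CT$ is rational over a finite extension $k'$ of $k$, a class of degree zero vanishes over each factor of $F\otimes_kk'$, so it is killed by $[k':k]$. By Proposition \ref{coprime}, it is killed by $2$ and by an odd integer. The second assertion follows from \cite[Theorem 2.11]{Me}.
\end{proof}

\section{Rational functions on the $p$-adic projective line}\label{sec3}

In this section and the next, $p$ is a prime dividing $m$. We put
$$K=\BQ_p,\qquad K_j=K(\sqrt{b_j}),\qquad M=K(\sqrt a,\sqrt m).$$
Let $v$ be the valuation of an algebraic closure $\bK$, with $v(p)=1$, and let $\mathfrak m=\{c\in\bK: v(c)>0\}$. For $\gamma\in\BQ$, the Gauss valuation $v_\gamma$ on $\bK(s)$ is given on polynomials by
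$$v_\gamma\Bigl(\sum c_es^e\Bigr)=\min_e\,\bigl(v(c_e)+e\gamma\bigr).$$
For $f,f'\in\bK(s)^\times$, we write $f\approx f'$ if $v_\gamma(f/f'-1)>0$ for every $\gamma\in\BQ$. This is an equivalence relation, compatible with products.

\begin{lem}\label{close}
Let $\alpha,\alpha'\in\bK$ satisfy $v(\alpha)=1/\ell$ and $\alpha'/\alpha\in1+\mathfrak m$. For every nonzero polynomial $g\in K(s)[x]$ of degree less than $\ell$, the functions $g(\alpha)$ and $g(\alpha')$ are nonzero, and $g(\alpha')\approx g(\alpha)$.
\end{lem}

\begin{proof}
After clearing denominators, we have $g=\sum_{e}\sum_{i<\ell}c_{e,i}s^ex^i$ with $c_{e,i}\in K$. For fixed $e$, the valuations of the nonzero terms $c_{e,i}\alpha^i$ are distinct modulo $\BZ$. Hence
$$v_\gamma(g(\alpha))=\min_{e,i}\,\bigl(v(c_{e,i})+e\gamma+i/\ell\bigr).$$
Since $v(\alpha'^i-\alpha^i)>i/\ell$ for all $i$, the valuation $v_\gamma(g(\alpha')-g(\alpha))$ is strictly larger.
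\end{proof}

\begin{lem}\label{parity}
Let $t\in K(s)^\times$ and $w_1,w_2\in M(s)^\times$ be functions with no zero or pole at $0$ and $\infty$. Assume that
$$t\approx N_{M(s)/K_j(s)}(w_j)\qquad\text{for } j=1,2.$$
Then $v(t(0))\equiv v(t(\infty))\pmod 2$.
\end{lem}

\begin{proof}
The group $\Gamma=\Gal(\bK/K)$ acts on $\Omega=\bK^\times/(1+\mathfrak m)$ with finite orbits, and $v$ is defined on $\Omega$. For $f\in\bK(s)^\times$ and $\omega\in\Omega$, let $n_f(\omega)$ be the sum of the orders of $f$ at the points of $\bK^\times$ belonging to the class $\omega$.

Let $c$ represent $\omega$, and multiply $f(cs)$ by a constant so that it becomes a unit for $v_0$. Factoring $f$ into linear factors, one sees that $n_f(\omega)$ is the order at $s=1$ of the reduction of this unit. Since $v_0(h(cs))=v_{v(c)}(h)$ for all $h\in\bK(s)$, the relation $f\approx f'$ implies $n_f=n_{f'}$.

The function $n_t$ is $\Gamma$-invariant. Factoring $t$ gives
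\begin{equation}\label{sum}
v(t(0))-v(t(\infty))=\sum_{\omega\in\Omega}n_t(\omega)\,v(\omega)=\sum_{\omega\in\Gamma\backslash\Omega}n_t(\omega)\cdot\#(\Gamma\omega)\,v(\omega).
\end{equation}
The left-hand side is an integer and $p$ is odd. So it is enough to show that each term on the right lies in $2\BZ[1/p]$.

First, an element of $\Omega$ fixed by the inertia group has its valuation in $\BZ[1/p]$. Otherwise some power of it would be the class of $\zeta p^{i/q}$, with $q\neq p$ a prime, $q\nmid i$, and $\zeta$ a root of unity of order prime to $p$. But some element of the inertia group multiplies $\zeta p^{i/q}$ by a primitive $q$-th root of unity, which does not lie in $1+\mathfrak m$. Applying this to the product of the elements of an orbit, we get
\begin{equation}\label{orbit}
\#(\Gamma'\omega)\,v(\omega)\in\BZ[1/p]
\end{equation}
for every subgroup $\Gamma'\subset\Gamma$ containing the inertia group. This applies to $\Gamma$ and to its subgroup $\Gamma_a=\Gal(\bK/K(\sqrt a))$ of index $2$.

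Suppose that the stabilizer of $\omega$ is contained in $\Gamma_a$. Then $\#(\Gamma\omega)=2\,\#(\Gamma_a\omega)$, and \eqref{orbit} shows that the corresponding term of \eqref{sum} lies in $2\BZ[1/p]$.

Otherwise there is $\sigma\in\Gamma$ with $\sigma\omega=\omega$ and $\sigma\sqrt a=-\sqrt a$. Such a $\sigma$ fixes one of $\sqrt m$ and $\sqrt{am}$, so it induces the generator of $\Gal(M/K_j)$ for some $j$. Then $t\approx w_j\cdot\sigma(w_j)$, and
$$n_t(\omega)=n_{w_j}(\omega)+n_{w_j}(\sigma^{-1}\omega)=2\,n_{w_j}(\omega).$$
By \eqref{orbit}, this term of \eqref{sum} also lies in $2\BZ[1/p]$.
\end{proof}

\section{A quaternion class which is constant on $R$-equivalence classes}

For a polynomial $g$ of degree less than $\ell$ and $\theta\in\{m,\theta_1,\theta_2\}$, put
$$\Phi_\theta(g)=\prod_{\alpha^\ell=\theta}g(\alpha).$$
This is a form of degree $\ell$ in the $\ell$ coefficients of $g$. The form $\Phi_m$ is defined over $\BQ$, and $\Phi_{\theta_j}$ is defined over $\BQ(\sqrt{b_j})$.

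By Hensel's lemma, $\theta_j/m=1+\sqrt{b_j}$ is the $\ell$-th power of an element of $1+\mathfrak m$. Multiplication by this element matches the roots of $x^\ell-m$ with those of $x^\ell-\theta_j$. So Lemma \ref{close} shows that, for every nonzero $g\in K(s)[x]$ of degree less than $\ell$, the three functions $\Phi_\theta(g)$ are nonzero and
\begin{equation}\label{approx}
\Phi_m(g)\approx\Phi_{\theta_j}(g)\qquad(j=1,2).
\end{equation}
This holds whichever coordinate $s$ is chosen on $\BP^1_K$.

\begin{thm}\label{invariant}
Let $Y$ be a smooth, projective, geometrically integral $K$-variety. Let $g\in K(Y)[x]$ be a nonzero polynomial of degree less than $\ell$, whose coefficients define a morphism $Y\to\BP^{\ell-1}_K$. Assume that there are $w_1,w_2\in M(Y)^\times$ with
\begin{equation}\label{norms}
\Phi_{\theta_j}(g)=N_{M(Y)/K_j(Y)}(w_j)\qquad(j=1,2).
\end{equation}
Then the class $\beta=(a,\Phi_m(g))\in\Br(K(Y))$ belongs to $\Br(U)$ for an open subset $U\subset Y$ containing $Y(K)$, and its evaluation factors through a map
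$$Y(K)/R\longrightarrow\Br(K).$$
\end{thm}

\begin{proof}
Let $U\subset Y$ be the inverse image of the open subset of $\BP^{\ell-1}_K$ on which the form
$$\Phi_m\cdot N_{K_1/K}(\Phi_{\theta_1})\cdot N_{K_2/K}(\Phi_{\theta_2})$$
does not vanish. We saw above that this form has no nontrivial zero over $K(s)$. So $U$ contains every $K$-point and every $K(s)$-point of $Y$. It is dense, because $K$ is algebraically closed in $K(Y)$, so that $x^\ell-m$ remains irreducible over $K(Y)$ and $x^\ell-\theta_j$ over $K_j(Y)$. The function $\Phi_m(g)/\Phi_{\theta_j}(g)$ is a unit on $U_{K_j}$.

Let $D$ be a prime divisor of $U$, with function field $\kappa$. The residue of $\beta$ at $D$ is the class of $a^{\ord_D\Phi_m(g)}$ in $\kappa^\times/\kappa^{\times2}$. Suppose that $a$ is not a square in $\kappa$. Since $(ab_1)(ab_2)=a^3m^2$, there is a $j$ for which $ab_j$ is not a square in $\kappa$. Then $a$ is not a square in $\kappa(\sqrt{b_j})$. An extension of $\ord_D$ to $K_j(Y)$ has ramification index $1$ and residue field $\kappa(\sqrt{b_j})$, so it is inert in $M(Y)$. By \eqref{norms}, it takes an even value on $\Phi_{\theta_j}(g)$, hence on $\Phi_m(g)$. The residue of $\beta$ at $D$ is thus trivial in all cases, and $\beta\in\Br(U)$ by purity.

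Let $f:\BP^1_K\to Y$ be a morphism. We must show that $f^*\beta$ is constant on $\BP^1(K)$. Let $F=K(\BP^1)$, and let $y\in U(F)$ be the point defined by $f$. Choose a dense open subset $U_0\subset U$ on which the coefficients of $g$ are regular with no common zero, and on which $w_1$ and $w_2$ are units. As $U$ is smooth, $y$ lifts to a point of $U(F[[\tau]])$ whose generic point $\tilde y$ lies in $U_0(F((\tau)))$. Write
$$g(\tilde y)=\tau^eg_0+\cdots,\qquad w_j(\tilde y)=\tau^{e_j}w_{j,0}+\cdots,$$
where $g_0\in F[x]$ is nonzero of degree less than $\ell$, where $w_{j,0}\in M(\BP^1)^\times$, and where the dots stand for terms of higher order in $\tau$. The three functions $\Phi_\theta(g_0)$ are nonzero, so comparing leading terms in \eqref{norms} gives
\begin{equation}\label{leading}
\ell e=2e_j,\qquad \Phi_{\theta_j}(g_0)=N_{M(\BP^1)/K_j(\BP^1)}(w_{j,0}).
\end{equation}
Put $t=\Phi_m(g_0)\in F^\times$. As $\ell e$ is even, $\Phi_m(g(\tilde y))$ is the product of $t$ and a square of $F((\tau))$. The class $\beta(\tilde y)$ is the image of $\beta(y)$ under the injective map $\Br(F)=\Br(F[[\tau]])\to\Br(F((\tau)))$. Hence
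$$f^*\beta=(a,t)\quad\text{in }\Br(F).$$

Take two distinct points of $\BP^1(K)$ which are not zeros or poles of $t$, $w_{1,0}$ or $w_{2,0}$, and choose the coordinate $s$ so that they are $0$ and $\infty$. By \eqref{approx} and \eqref{leading}, Lemma \ref{parity} applies, so $v(t(0))\equiv v(t(\infty))\pmod2$. Now $K(\sqrt a)/K$ is the unramified quadratic extension, so for $c\in K^\times$ the class $(a,c)\in\Br(K)$ depends only on the parity of $v(c)$. Thus $f^*\beta$ takes the same value at these two points.

The evaluation of $f^*\beta$ is therefore constant outside a finite subset of $\BP^1(K)$. It is defined on all of $\BP^1(K)$ and is locally constant for the $p$-adic topology, so it is constant.
\end{proof}

\section{$R$-equivalence on $\CT^c$ and on its symmetric powers}

We return to the notation of \S\ref{sec2}: the integer $m$ is a product of $r\geq1$ distinct primes admissible for $(k,\ell)$, and $\CT$ is the universal torsor attached to \eqref{eqP}.

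\begin{thm}\label{main}
Let $1\leq n<\ell$, and let $Y$ be a smooth projective $k$-variety birational to $\Sym^n\CT$. Then
$$\#\,Y(k)/R\geq2^{r-1},\qquad\text{and}\qquad \#\,Y(\BQ_p)/R\geq2\quad\text{for every } p\mid m.$$
In particular, $\Sym^n\CT$ is not retract rational over $k$, although $\CT^c$ is universally $CH_0$-trivial.
\end{thm}

\begin{proof}
By birational invariance, we may choose the model $Y$. Let $Y_0\subset\Sym^n(W\times\BA^2)$ be the smooth open subset parametrizing sets of $n$ distinct points. By Proposition \ref{model}, it is birational to $\Sym^n\CT$.

A point of $W$ is a quadruple $(u_0,u_1,Z_1,Z_2)$ with
$$u_0-\xi_ju_1=N_{E_j(\sqrt a)/E_j}(Z_j)\neq0\qquad(j=1,2).$$
To $n$ such points, indexed by $i$, we attach
$$g=\prod_{i=1}^n\bigl(u_0^{(i)}-u_1^{(i)}x\bigr),\qquad w_j=\prod_{i=1}^nN_{E_j(\sqrt a)/L}\bigl(Z_j^{(i)}\bigr).$$
These expressions are symmetric in the $n$ points. So the coefficients of $g$ are regular functions on $Y_0$, with no common zero, and $w_j$ is a unit on $(Y_0)_L$. By transitivity of norms,
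$$\Phi_{\theta_j}(g)=N_{E_j/k_j}\bigl(g(\xi_j)\bigr)=N_{L/k_j}(w_j).$$
Let $Y$ be a smooth projective compactification of $Y_0$ to which the morphism $Y_0\to\BP^{\ell-1}$ given by the coefficients of $g$ extends. For each $p\mid m$, Theorem \ref{invariant} applies to $Y_{\BQ_p}$. The class $\beta=(a,\Phi_m(g))$ thus defines a map
$$\beta_p:Y(\BQ_p)/R\longrightarrow\Br(\BQ_p).$$

Let $c\in k^\times$ be a norm for both $L/k_1$ and $L/k_2$, say $c=N_{L/k_j}(z_j)$. Then $Q_c=(c,0,z_1,z_2)$ is a $k$-point of $W$. Put $Q_1=(1,0,1,1)$, choose distinct points $A_1,\dots,A_n\in\BA^2(k)$, and let
$$y_c=\{(Q_c,A_1),(Q_1,A_2),\dots,(Q_1,A_n)\}\in Y_0(k).$$
At this point $g$ is the constant polynomial $c$, so $\Phi_m(g)=c^\ell$ and
\begin{equation}\label{value}
\beta_p(y_c)=(a,c)\in\Br(\BQ_p).
\end{equation}

Let $I$ be a set of prime divisors of $m$, of even cardinality. There is a quaternion algebra over $\BQ$ ramified exactly at the primes in $I$. These primes are inert in $\BQ(\sqrt a)$ and ramified in $\BQ(\sqrt{b_1})$ and $\BQ(\sqrt{b_2})$, so each of these three fields splits the algebra. It can therefore be written $(a,c_I)$ with $c_I\in\BQ^\times$, and $c_I$ is a norm for both $L/k_1$ and $L/k_2$. By \eqref{value}, $\beta_p(y_{c_I})\neq0$ if and only if $p\in I$. The $2^{r-1}$ points $y_{c_I}\in Y(k)$ thus lie in distinct $R$-equivalence classes.

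The same construction can be made over $\BQ_p$. Every quaternion algebra over $\BQ_p$ is split by every quadratic field extension, so every $c\in\BQ_p^\times$ is allowed. The choices $c=1$ and $c=p$ give different values of $\beta_p$, so $\#\,Y(\BQ_p)/R\geq2$.

It follows that $Y$ is not retract rational over $\BQ_p$, hence not over $k$. The assertion on $\CT^c$ is Corollary \ref{trivial}.
\end{proof}

\begin{exam}\label{overQ}
Take $k=\BQ$ and $\ell=3$, so that $a=-3$. The admissible primes are the odd primes congruent to $2$ modulo $3$. Proposition \ref{coprime} and Theorem \ref{main} with $n=1$ give Theorem \ref{intro1}. The first case is $m=5$, that is, the surface
$$y^2+3z^2=(x^6-10x^3-100)(x^6-10x^3+400).$$
For $m=55$, the variety $\CT^c$ has two $\BQ$-points which are not $R$-equivalent, but which become so over $\BQ(\sqrt{-3})$ and over a number field of odd degree.
\end{exam}

\begin{cor}\label{fg}
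Theorem \ref{intro2} holds.
\end{cor}

\begin{proof}
The field $k$ has only finitely many quadratic subfields. So there is an odd prime $\ell>N$ such that $a=(-1)^{(\ell-1)/2}\ell$ is not a square in $k$. By Lemma \ref{primes}, we can take for $m$ a product of $r$ admissible primes with $2^{r-1}\geq N$. We conclude by Proposition \ref{coprime} and Theorem \ref{main}.
\end{proof}

The same torsors fail weak approximation over the function field of the $p$-adic line, and no reciprocity law for unramified cohomology accounts for the failure:

\begin{cor}
Let $p\mid m$ and $F=\BQ_p(s)$. Let $F_0$ and $F_\infty$ be the completions of $F$ at $s=0$ and $s=\infty$. Then $\CT(F)$ is not dense in $\CT(F_0)\times\CT(F_\infty)$, while
$$H^i_{nr}(\CT^c_F,\BQ/\BZ(j))=H^i(F,\BQ/\BZ(j))\qquad\text{for all } i,j.$$
\end{cor}

\begin{proof}
The equalities come from Corollary \ref{trivial}. Let $Y$ be the model used in the proof of Theorem \ref{main} for $n=1$, and let $V$ be a dense open subset common to $\CT$ and $Y$. The function $\beta_p$ is locally constant and nonconstant on $Y(\BQ_p)$, and $V(\BQ_p)$ is dense in $Y(\BQ_p)$. So there are $q_0,q_\infty\in V(\BQ_p)$ with $\beta_p(q_0)\neq\beta_p(q_\infty)$. A point of $\CT(F)$ close enough to $(q_0,q_\infty)\in\CT(F_0)\times\CT(F_\infty)$ would define a morphism $\BP^1_{\BQ_p}\to Y$ sending $0$ to $q_0$ and $\infty$ to $q_\infty$. This contradicts Theorem \ref{invariant}.
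\end{proof}

\end{document}
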